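\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Kb}{\overline{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hh}{\widehat h}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddc}{dd^c}

\title{Vertical tangencies and eventual stability over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational map over a function field of characteristic zero and let $\beta$ be a non-periodic point such that $(f,\beta)$ is not isotrivial. We prove that the equations $f^n(z)=\beta$ have a bounded number of irreducible factors, unless $f$ is a flexible Latt\`es map, in which case this may fail. This settles the eventual stability conjecture of Jones and Levy for these fields. The proof uses the vertical tangencies of the preimage curves.
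\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a rational map of degree $d\geq2$ over a field $K$ and let $\beta\in\P^1(K)$. The absolute Galois group of $K$ acts on the iterated preimages of $\beta$, and the first question about this action is to count its orbits. The pair $(f,\beta)$ is \emph{eventually stable} if the number of irreducible factors over $K$ of the equation $f^n(z)=\beta$ is bounded independently of $n$. Here the equation is seen as a binary form of degree $d^n$ and factors are counted with multiplicity.

Eventual stability fails when $\beta$ is periodic. Jones and Levy \cite{JL} conjectured that it holds for every non-periodic $\beta$ when $K$ is a number field, and also when $K$ is a function field and $(f,\beta)$ is not \emph{isotrivial}, that is, not conjugate over $\Kb$ to a pair with constant coefficients. The property is necessary for the arboreal Galois group to have finite index, and it is a main step towards dynamical analogues of Serre's open image theorem.

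The known cases concern special maps or special points. They include maps having a reduction which is bijective on residue classes \cite{JL}, and polynomials for which $\beta$ escapes at a suitable place \cite{In}. Over function fields of characteristic zero, see \cite{BT} for cubic polynomials and \cite{BDGHT} for unicritical polynomials.

We will treat arbitrary rational maps over these function fields. Let us first describe the geometry when $K$ is the function field of a curve $B$. Then $f$ is a family $(f_t)$ over a Zariski open set $U\subset B$, and $F(t,z):=(t,f_t(z))$ is a self-map of $U\times\P^1$. We have to count the components of the preimage by $F^n$ of the graph of $\beta$. Following Berteloot and Dinh \cite{BD}, we lift $F$ to the space of tangent directions. In terms of the slope $v=dz/dt$, the lift is
\begin{equation}\label{e:lift}
\widehat F(t,z,v)=\big(t,\ f_t(z),\ f_t'(z)v+\partial_tf_t(z)\big).
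\end{equation}
The key idea of \cite{BD} is that the bifurcations of the quadratic family are recorded by the vertical tangencies $v=\infty$ of the preimages of a curve. These tangencies are created on the critical set and persist under pull-back. We will see that they also force irreducibility.

\begin{theorem}\label{t:main}
Let $K$ be a finitely generated extension of an algebraically closed field $k$ of characteristic zero. Let $f\in K(z)$ be a map of degree $d\geq2$ which is not a flexible Latt\`es map, and let $\beta\in\P^1(K)$ be a non-periodic point. If $(f,\beta)$ is not isotrivial, then it is eventually stable. Equivalently, there is a constant $\kappa>0$ such that
$$[K(y):K]\geq\kappa d^n\quad\text{for all } n\geq0 \text{ and } y\in f^{-n}(\beta).$$
\end{theorem}

Latt\`es maps have to be excluded. Let $f$ be induced by the multiplication by $6$ on a non-isotrivial elliptic curve, and let $\beta$ come from a point $P$ of order $2$. Then $\beta$ is not periodic. However, the solutions of $6^nX=P$ have orders $2^{n+1}3^j$ with $0\le j\le n$, so there are at least $n+1$ factors. Thus the conjecture holds over function fields of characteristic zero after this one correction. We prove nothing about its number field case or about positive characteristic.

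Besides \cite{BD}, we borrow several ideas. Obtaining Galois elements from simple zeros along critical orbits is a standard method, see \cite{BT,BDGHT}, and checking simplicity modulo a prime goes back to Gleason. Section \ref{s:green} adapts the regularization of Favre and Rivera-Letelier \cite{FRL} and the variational argument of \cite{CLT} to a question of Sookdeo \cite{So}. Section \ref{s:bif} uses ideas of Baker and DeMarco \cite{BDM}, of De Th\'elin, Gauthier and Vigny \cite{DGV}, and of Levin \cite{Le}. The auxiliary differential equations of Section \ref{s:contact} come from the method of Kolchin and Osgood \cite{Ko,Os}. Ji and Xie \cite{JX} recently applied bifurcation theory to a related problem, the growth of the genus and gonality of curves of small height.

Our proof would be much shorter with a positive answer to the following problem. We only solve a special case of it, in Proposition \ref{p:special}.

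\begin{problem}
Assume that $f$ is not isotrivial and that $\beta$ is not postcritical. Are there only finitely many parameters at which the graph of $\beta$ is tangent to a postcritical curve of $F$?
\end{problem}

Here is an outline of the proof. A component of the $n$-th preimage does not split at a later step if it meets the postcritical curves transversally often enough. Suppose that an earlier preimage has a vertical tangency at a point $R$. Postcritical curves are graphs with good reduction, so their slopes are integral at almost all primes. Hence an intersection point which is congruent to $R$ modulo a large prime is automatically transverse. We find such points for a set of $n$ of density one, and deduce that the components have degree $d^{n-o(n)}$. On the other hand, the dynamics of $\widehat F$ shows that the non-transverse intersections have total multiplicity $O(d^{\theta n})$ with $\theta<1$. These are too few to split such large components. The families where no suitable $R$ exists are treated by an expansion argument.

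\medskip\noindent
{\bf Notation.} A point is \emph{wandering} if it is not preperiodic. We write $h$ for the Weil height and $\hh$ for the canonical height. The letter $C$ denotes constants which may change from line to line.

Let $E$ be a number field or the function field of a curve over $\Qb$. We write $\int\cdot\,dw$ for the usual weighted sum over the places of a finite extension of $E$ containing the data, normalized to be independent of the extension. If $S$ is a set of places of $E$, then $\int_S$ is the part of the sum lying above $S$. The chordal distance on $\P^1$ is $[x,y]_w\le1$ and we set $\lambda_w(x,y):=-\log[x,y]_w$.

The following consequences of \eqref{e:lift} will be used repeatedly.
\begin{itemize}
\item[(L1)] Finite slopes are sent to finite slopes. Outside the critical set, the vertical direction is sent to the vertical direction.
\item[(L2)] If $c(t)$ is a critical point of $f_t$ depending holomorphically on $t$, every finite slope at $(t,c(t))$ is sent to the slope of the graph of $f_t(c(t))$.
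\end{itemize}

\section{Green functions and small points}\label{s:green}

In this section, $\phi$ is a rational map of degree $d\geq 2$ over a field $E$ as above. Our goal is Proposition \ref{p:density}, which will provide the congruences.

Let $\mu_w$ be the equilibrium measure of $\phi$ on the Berkovich line at $w$. Let $g_w(x,y)=\lambda_w(x,y)+u_w(x)+u_w(y)$ be its Arakelov--Green function. The function $u_w$ is continuous, and it vanishes at the places of good reduction. By \cite[Ch.~10]{BR}, we have $\int g_w(x,\cdot)\,d\mu_w=0$ and
\begin{equation}\label{e:green}
\int g_w(x,y)\,dw=\hh(x)+\hh(y)\ \text{ for } x\ne y,\qquad g_w(\phi(x),y)=\sum_{\phi(y')=y}g_w(x,y').
\end{equation}

\begin{lemma}\label{l:kernel}
For every $N\geq2$, there are symmetric functions $\Delta_w$ satisfying
$$0\le\Delta_w\le\lambda_w+1\quad\text{and}\quad 4\Delta_w(x,y)\geq\min\big(\Delta_w(x,a),\Delta_w(y,a)\big)$$
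with the following property. If $Z\subset\P^1(\overline E)$ has at most $N$ points, $\sum_{z\in Z}\hh(z)\le H$ and $a\in\P^1(\overline E)\setminus Z$, then
\begin{enumerate}
\item $\int\sum_{z\ne z'\in Z}\Delta_w(z,z')\,dw\le CN\log N$;
\item $\int\big|\sum_{z\in Z}(g_w-\Delta_w)(z,a)\big|\,dw\le C\sqrt N\log N$;
\item $\int\big|\sum_{z\in Z}g_w(z,a)\big|\,dw\le N\hh(a)+C\sqrt N\log N$.
\end{enumerate}
The constant $C$ only depends on $d$, $H$ and a bound for the height of $\phi$.
\end{lemma}

\proof
Let $\Phi$ be a homogeneous lift of $\phi$ and set $\tau_w:=\log(\|\Phi(X)\|_w/\|X\|_w^d)$. Up to a constant, $u_w=\sum_{j\geq0}d^{-j-1}\tau_w\circ\phi^j$. The usual resultant estimates give numbers $c_w\geq0$, with $\int c_w\,dw\le C$ and $c_w\geq1$ at archimedean places, such that $\phi$ is $e^{c_w}$-Lipschitz and $\tau_w$ has oscillation at most $c_w$. Moreover, $\tau_w$ is $e^{c_w}$-Lipschitz if $w$ is archimedean, and constant on open balls of radius $e^{-c_w}$ otherwise.

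Set $\rho_w:=N^{-Ac_w}$ with $A$ large in terms of $d$. By cutting the series at $j\simeq\frac A4\log N$, we see that the oscillation of $u_w$ on balls of radius $\sqrt{\rho_w}$ is at most a small multiple of $c_w/N$. Define
$$\Delta_w(x,y):=\tfrac12\log\big(1+\rho_w^2/[x,y]_w^2\big)\quad\text{or}\quad\Delta_w(x,y):=\log^+\big(\rho_w/[x,y]_w\big)$$
according to whether $w$ is archimedean or not. The first two properties are clear.

We claim that $\eta_w(x):=\int\Delta_w(x,\cdot)\,d\mu_w\le c_w/N$. Indeed, $\mu_w-\ddc u_w$ is the spherical measure or the Dirac mass at the Gauss point, and contributes $O(\rho_w)$ or $0$ respectively. Moreover, $\ddc\Delta_w(x,\cdot)=\nu-\delta_x$, where the probability measure $\nu$ is carried by the ball of centre $x$ and radius $\sqrt{\rho_w}$, up to a mass $O(\rho_w)$ in the archimedean case. An integration by parts gives the claim.

The kernel $\lambda_w-\Delta_w$ is positive semi-definite on measures of mass zero. Indeed, up to a constant, it is a mixture of Gaussian kernels on the sphere, or of the indicator functions of the relations $[x,y]_w<s$. Apply this to $\nu-(\int d\nu)\mu_w$ for a finitely supported signed measure $\nu$. We obtain that
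$$\Gamma_w(x,y):=(g_w-\Delta_w)(x,y)+\eta_w(x)+\eta_w(y)$$
is positive semi-definite. We also have $\Gamma_w(x,x)\le Cc_w\log N$. Hence \eqref{e:green} gives
$$\int\Big(\sum_{z,z'\in Z}\Gamma_w(z,z')+\sum_{z\ne z'}\Delta_w(z,z')\Big)dw\le2NH+CN\log N.$$
Both sums are non-negative, and (1) follows. The Cauchy--Schwarz inequality, first for $\Gamma_w$ and then for $dw$, gives (2). Finally, (2) and \eqref{e:green} imply that $\int\sum_z\Delta_w(z,a)\,dw\le N\hh(a)+C\sqrt N\log N$. Together with (2), this gives (3).
\endproof

We will use two classical results on a semipositive adelic line bundle $\overline L$ of positive degree on a smooth projective curve over $E$. For every sequence of distinct points $x_n$, \emph{Zhang's inequality} says that $\liminf h_{\overline L}(x_n)\geq\overline L^2/(2\deg L)$. If $h_{\overline L}(x_n)$ tends to this bound, the Galois orbits of $x_n$ equidistribute at each place towards $c_1(\overline L)_w/\deg L$. See \cite{Zh,Yu} for number fields and \cite{Gu} for function fields.

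Let $\pi:W\to\P^1$ be a finite map, where $W$ is a smooth projective geometrically connected curve over $E$. Let $Q\in W(E)$ and $a:=\pi(Q)$. Let $S$ be a finite set of places, containing the archimedean ones, outside which $\phi$ has good reduction and $\pi$ extends to a finite map on a given smooth model of $W$. For $w\notin S$, let $\lambda_{Q,w}(x)\geq0$ be the local intersection number of $x$ and $Q$ in this model.

\begin{lemma}\label{l:escape}
If $x_n\in W(\overline E)$ are distinct points with $\hh(\pi(x_n))\to0$, then
$$\liminf_{n\to\infty}\Big(\int_Sg_w(\pi(x_n),a)\,dw+\int_{S^c}\lambda_{Q,w}(x_n)\,dw\Big)\geq\frac{\hh(a)}{\deg\pi}\cdot$$
\end{lemma}

\proof
Let $\overline L$ be the pull-back by $\pi$ of $\mathcal O(1)$ with its canonical metrics, so that $\overline L^2=0$. Set $\nu_w:=\pi^*\mu_w/\deg\pi$. Choose Green functions $\lambda_{Q,w}$ for $w\in S$ which make $\mathcal O(Q)$ a semipositive adelic line bundle $\overline N$. Zhang's inequality for $\overline L+\epsilon\overline N$, with $\epsilon\to0$, gives
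$$\liminf\int\lambda_{Q,w}(x_n)\,dw\geq\frac{\overline L\cdot\overline N}{\deg\pi}\geq\frac{\hh(a)}{\deg\pi}+\int_S\Big(\int\lambda_{Q,w}\,d\nu_w\Big)dw.$$
For $w\in S$, the function $g_w(\pi(\cdot),a)-\lambda_{Q,w}$ is lower semicontinuous because $\pi^*(a)-Q$ is effective. Its $\nu_w$-integral is $-\int\lambda_{Q,w}\,d\nu_w$. By equidistribution, the lower limit of its averages on the Galois orbits of $x_n$ is at least this integral. It remains to add these inequalities.
\endproof

\begin{proposition}\label{p:density}
Assume that $E$ is a number field, $a$ is wandering and $b\in\P^1(E)$ is not periodic. Then for all $n$ outside a set of density zero, every point of $\pi^{-1}(\phi^{-n}(b))$ is congruent to $Q$ modulo some prime of $\Qb$ not lying above $S$.
\end{proposition}

\proof
Let $\mathcal N$ be the set of $n$ for which this fails. The sets $\phi^{-n}(b)$ are pairwise disjoint. By Lemma \ref{l:escape}, there is $\kappa>0$ such that for each large $j\in\mathcal N$, some $z_j\in\phi^{-j}(b)$ satisfies $\int_Sg_w(z_j,a)\,dw\geq\kappa$. The same then holds for its conjugates over $E$.

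By \cite[Th.~1.14]{Ba1}, there are $A_1,A_2>0$ such that an extension of $E$ of degree $D$ contains at most $A_2D\log(2D)$ points with $\hh\le A_1/D$. Applying this to the points $\phi^i(z_j)$ with $i\le j/2$, we see that $z_j$ has at least $\sqrt j$ conjugates when $j$ is large.

Fix a large constant $A$. We divide $\mathcal N\cap[n,2n]$ into two parts.

\medskip\noindent
{\bf Case 1.} Consider the $j$ such that $\lambda_w(z_j,a)\geq An$ for some $w$ above $S$. As $\phi$ is Lipschitz, we have $\lambda_w(\phi^j(a),b)\geq(A-C)n$. If $j<j'$ correspond to the same place of $E$, it follows that $\lambda_w(\phi^{j'-j}(b),b)\geq n$. Since $b$ is not periodic, Liouville's inequality bounds the left side by $Cd^{j'-j}$. So there are $O(n/\log n)$ such integers $j$.

\medskip\noindent
{\bf Case 2.} Suppose that there are $M\geq1$ other integers $j$. Form a set $Z$ by taking $\lfloor\sqrt n\rfloor$ conjugates of each $z_j$. We apply Lemma \ref{l:kernel} with $N=M\lfloor\sqrt n\rfloor$ and $H$ bounded. The sum $X_w:=\sum_{z\in Z}\Delta_w(z,a)$ satisfies $\int_SX_w\,dw\geq\kappa N/2$. Above $S$, each of its terms is at most $\ell:=An+1$. Therefore,
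$$X_w^2\le\ell X_w+4\ell\sum_{z\ne z'}\Delta_w(z,z').$$
Integrating gives $(\int_SX_w\,dw)^2\le C\ell\,(\int_SX_w\,dw+N\log N)$. Hence $N\le Cn\log N$ and $M=O(\sqrt n\log n)$. The proposition follows.
\endproof

\section{Some tools from bifurcation theory}\label{s:bif}

Until the last step of the paper, we work under the following hypothesis.
\begin{itemize}
\item[(H)] $K=\Qb(B)$ for a smooth projective curve $B$. The map $f$ is not isotrivial, its critical points are defined over $K$, and one of them is wandering. The point $\beta$ is not periodic and is not in the forward orbit of a critical point.
\end{itemize}
Let $U\subset B$ be an affine open set over which $f$ has good reduction, and fix an embedding $\Qb\subset\C$. We view $a\in\P^1(K)$ as a map $B\to\P^1$ and write $a_n:=f^n(a)$. Let $\hh(a)$ be its canonical height over $K$, which is positive exactly when $a$ is wandering \cite{Ba2}. For $t\in U(\Qb)$, let $\hh_t(a)$ be the canonical height of $a(t)$ for $f_t$.

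Let $h_B\geq1$ be a height of degree one on $B$. By \cite{CS}, the canonical height of $f_t$ differs from $h$ by $O(h_B(t))$, and $\hh_t(a)/h_B(t)\to\hh(a)$ when $h_B(t)\to\infty$. Hence, for $a$ wandering and $n$ large,
\begin{equation}\label{e:small}
a_n(t)=\beta(t)\quad\Longrightarrow\quad h_B(t)\le C\ \text{ and }\ \hh_t(a)\le Cd^{-n}.
\end{equation}

Let $\omega$ be the spherical probability measure. The \emph{bifurcation measure} $m_a$ on $U(\C)$ satisfies $d^nm_a=a_n^*\omega+\ddc\psi_n$, where the $\psi_n$ are continuous and locally uniformly bounded. It has no atoms, and it is non-zero if $a$ is wandering. In that case, along any sequence of distinct parameters with $\hh_t(a)\to0$, the Galois orbits over a number field of definition equidistribute towards the normalization of $m_a$, see \cite[Th.~5.4.3]{YZ}.

\begin{lemma}\label{l:prop}
Let $a,a'\in\P^1(K)$ be wandering. Assume that $\hh_t(a)$ and $\hh_t(a')$ tend to $0$ along the same sequence of distinct parameters. Then $\hh_t(a)/\hh(a)=\hh_t(a')/\hh(a')$ for all $t\in U(\Qb)$.
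\end{lemma}

\proof
Endow $\mathcal O(1)$ with the Fubini--Study metric at archimedean places and the standard metric elsewhere. Let $A_n$ be its pull-back by $a_n$ divided by $\deg a_n=d^n\hh(a)+O(1)$, and define $A_n'$ similarly. These are nef adelic line bundles of degree one on $B$, and
$$h_{A_n}(t)=\hh_t(a)/\hh(a)+O(d^{-n}h_B(t)).$$
The given sequence has bounded height. So Zhang's inequality gives $(A_n+A_n')^2=O(d^{-n})$. As $A_n^2$, $A_n\cdot A_n'$ and $A_n'^2$ are non-negative, each of them is $O(d^{-n})$.

Fix $t\in U(\Qb)$ and a local coordinate $s$ at $t$. Choose a finite set of places $S$, containing the archimedean ones, outside which $B$, $s$ and $f$ have good reduction along $t$. Set $\rho_w:=1$ for $w\notin S$ and $\rho_w:=e^{-Cn}$ for $w\in S$, with $C$ large. Then $a_n$ and $a_n'$ send the disc $\{|s|_w<\rho_w\}$ around $t$ into a residue class, or into a hemisphere if $w$ is archimedean.

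Let $N_n$ be $\mathcal O(t)$ with the Green functions equal to $\log(\rho_w/|s|_w)$ on these discs and to $0$ elsewhere. Their integrals against the curvature of $A_n$ or $A_n'$ vanish at finite places and are $O(d^{-n})$ at the other ones. So
$$N_n\cdot A_n=h_{A_n}(t)+o(1),\qquad N_n\cdot A_n'=h_{A_n'}(t)+o(1),\qquad N_n^2=O(n).$$
By the arithmetic Hodge index theorem, the intersection form is negative semi-definite in degree zero. Thus
$$\big|(A_n-A_n')\cdot(N_n-A_n)\big|^2\le\big|(A_n-A_n')^2\big|\,\big|(N_n-A_n)^2\big|=O(nd^{-n}).$$
It follows that $h_{A_n}(t)-h_{A_n'}(t)\to0$.
\endproof

Set $\epsilon_0:=\frac15\log d$. On a coordinate disc $\Omega\Subset U(\C)$, denote by $\|\partial_ta_n\|$ the spherical derivative of $a_n$. The next lemma is a weak form of the estimates in \cite{DGV}.

\begin{lemma}\label{l:growth}
We have $m_a\{t\in\Omega:\ \|\partial_ta_n\|\le e^{\epsilon_0n}\}\to0$ as $n\to\infty$.
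\end{lemma}

\proof
We work near $\overline\Omega$. For $j=1,2$, set $\theta_j:=\max(\log\|\partial_ta_n\|,j\epsilon_0n)$. Then $0\le\theta_j\le Cn$ and $\ddc\theta_j\geq-2a_n^*\omega$. So $\ddc\theta_j$ has locally total variation $O(d^n)$. The function $\chi:=(\theta_2-\theta_1)/(\epsilon_0n)$ takes values in $[0,1]$. It equals $1$ on the set of the lemma and vanishes where $\|\partial_ta_n\|\geq e^{2\epsilon_0n}$.

The total variation of $\ddc\chi$, and hence the $L^1$ norm of $d\chi$, is locally $O(d^n/n)$. For a cut-off function $\rho$ equal to $1$ on $\Omega$, we obtain
$$\int\rho\chi\,dm_a=d^{-n}\int\rho\chi\,a_n^*\omega+d^{-n}\int\psi_n\,\ddc(\rho\chi)\le Cd^{-n}e^{4\epsilon_0n}+C/n.$$
The right side tends to $0$.
\endproof

We say that $f$ is \emph{special} if the functions $t\mapsto\hh_t(c)$, for $c$ a wandering critical point, are all proportional.

\begin{proposition}\label{p:special}
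If $f$ is special, there are only finitely many $t\in U$ at which the graph of $\beta$ is tangent to the graph of $c_n$ for some critical point $c$ and some $n\geq1$.
\end{proposition}

\proof
Assume the contrary. For each such $t$, choose $(c,n)$ with $n$ minimal. By (L2), the points $z_i:=c_i(t)$ with $1\le i<n$ are not critical. By (H), only finitely many $t$ occur when $c$ is preperiodic or $n$ is bounded. So we can work along a sequence of distinct $t$ for which $c$ is a fixed wandering point and $n\to\infty$. By \eqref{e:small}, the height of $f_t$ and the sum of the canonical heights of the $z_i$ are bounded. Since $f$ is special, $\hh_t(c')=O(d^{-n})$ for every critical point $c'$.

Let $n_1\le n$ be maximal such that no point occurs three times among $z_1,\dots,z_{n_1-1}$. If $n_1<n$, then $\beta(t)$ is periodic of some period $p<n_1/2$, and $z_{n_1-2p}$ is in its cycle. Each period occurs for finitely many $t$. Hence $p\to\infty$ in this case, and $n_1\to\infty$ in all cases.

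Fix a coordinate disc $\Omega\Subset U(\C)$ with $m_c(\Omega)>0$, and replace $t$ by a random Galois conjugate. Let $g_t$ and $u_t$ be the complex functions of Section \ref{s:green} for $f_t$. Let $L(t)\geq\frac12\log d$ be the Lyapunov exponent of its equilibrium measure. By comparing Laplacians and integrals, we have
$$\log\|Df_t(z)\|=L(t)-\sum_{c'}g_t(z,c'(t))+2u_t(f_t(z))-2u_t(z),$$
where the critical points $c'$ are counted with multiplicity. Set $\Pi_k:=\prod_{1\le i<k}\|Df_t(z_i)\|$. Lemma \ref{l:kernel}(3) shows that for $k\le n_1$, the expectation of $|\log\Pi_k-kL(t)|$ on the event $t\in\Omega$ is $O(k^{2/3})$. If $n_1<n$, the same argument applies to the multiplier of the cycle.

Let $\delta>0$ be small and $k_0$ be large. Apply Markov's inequality for $k=n_1$ and for the integers $k=\lceil(1+\delta)^jk_0\rceil<n_1$. Then interpolate, using the upper bound for $\|Df_t\|$ on $\Omega$. Outside an event of probability at most $C_\delta k_0^{-1/3}+o(1)$, every conjugate $t\in\Omega$ satisfies
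$$|\log\Pi_k-kL(t)|\le C_1\delta k\ \text{ for } k_0\le k\le n_1,\qquad \Pi_k\geq2\Pi_{k-p}\ \text{ for } n_1<k\le n.$$
Here $C_1$ only depends on $\Omega$. Fix $\delta$ with $C_1\delta<\epsilon_0/3$. For these conjugates, $\Pi_n/\Pi_{k_0}\to\infty$ and $\sum_{k_0<k\le n}\Pi_{k_0}/\Pi_k\le Ce^{2\epsilon_0k_0/3}$.

Set $v_k:=\|\partial_tc_k\|$. By Lemma \ref{l:growth} and equidistribution, if $k_0$ is large and we are far enough in the sequence, one of these conjugates also satisfies $v_{k_0}>e^{\epsilon_0k_0}$. By \eqref{e:lift}, $v_{k+1}\geq\|Df_t(z_k)\|v_k-C$. It follows that
$$v_n\Pi_{k_0}/\Pi_n\geq v_{k_0}-Ce^{2\epsilon_0k_0/3}\geq1.$$
So $v_n\to\infty$. But the tangency gives $v_n=\|\partial_t\beta\|$, which is bounded on $\Omega$. This is a contradiction.
\endproof

\section{Estimates on the orders of contact}\label{s:contact}

In this section, we use the lifted map to bound the total tangency between an orbit and $\beta$. The places of $K$ are the points $t\in B$, and $\lambda_t(a,\beta)$ is the intersection multiplicity of the two graphs above $t$.

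After a finite extension and a change of coordinate, we can assume here that $f(\infty)=\infty$. This does not affect the estimate we are aiming at. Let $\partial$ be the derivation of $\Kb$ with respect to a non-constant function $s\in K$. Write $\widehat y:=(y,\partial y)$ and $\widehat f(z,v):=(f(z),f'(z)v+f^\partial(z))$, where $f^\partial$ is the derivative of $f$ with $z$ fixed. This is \eqref{e:lift} on the generic fibre, and $\widehat f(\widehat y)=\widehat{f(y)}$. An irreducible curve in the $(z,v)$-plane over $\Kb$ is \emph{horizontal} if $z$ is not constant on it.

\begin{lemma}\label{l:riccati}
There is $0<\gamma<1/4$ such that, for $k$ large, $\widehat f^k$ does not send any horizontal curve of degree at most $d^{\gamma k}$ into a curve of degree at most $d^{\gamma k}$.
\end{lemma}

\proof
Let $c$ be a wandering critical point. As $h(c_l)\to\infty$, we can fix $l\geq 4$ such that the cross-ratio of $c_1,c_2,c_3,c_l$ is not in $\Qb$.

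Let $Z_0$ be a curve contradicting the lemma and let $Z_i$ be the closure of $\widehat f^i(Z_0)$. Denote by $e_i$ the degree of $z$ on $Z_i$ and by $\kappa_i\le d$ the degree of $Z_i\to Z_{i+1}$. We have $\kappa_ie_{i+1}=de_i$. So $e_0\le\dots\le e_k\le d^{\gamma k}$, and there are at most $C\gamma k$ indices with $\kappa_i<d$.

Let $p_i$ be the number of poles of $v$ on the smooth projective model of $Z_i$, counted with multiplicity, where $v$ is replaced by $-v/z^2$ above $z=\infty$. In these charts, $\widehat f$ is affine in $v$ with regular coefficients. Hence $p_i\geq\kappa_ip_{i+1}$ and
$$d^{\gamma k}\geq p_0\geq\kappa_0\cdots\kappa_{i-1}p_i\geq d^{i-\gamma k}p_i.$$
Thus $p_i=0$ for $k/2\le i\le k$. If $\gamma$ is small, there is $k/2\le i\le k-l$ with $e_i=e_{i+l}$.

Let $R_i(z)$ be the average of $v$ on the fibre of $Z_i$ above $z$. Since $p_i=p_{i+l}=0$, both $R_i$ and $R_{i+l}$ are polynomials of degree at most $2$. The map $\widehat f^l$ is an affine bijection between general fibres of $Z_i$ and $Z_{i+l}$. So
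$$R_{i+l}(f^l(z))=(f^l)'(z)R_i(z)+(f^l)^\partial(z).$$
For $1\le j\le l$, evaluate this at a critical point of $f^l$ with image $c_j$. We get $\partial c_j=R_{i+l}(c_j)$. But four solutions of a Riccati equation have a constant cross-ratio. This contradicts the choice of $l$.
\endproof

\begin{proposition}\label{p:contact}
For every wandering $a\in\P^1(K)$, there is $\theta<1$ such that for $n$ large
$$T_n(a):=\sum_{t\in B}\big(\lambda_t(a_n,\beta)-1\big)^+\le d^{\theta n}.$$
\end{proposition}

\proof
Heights are taken over $K$. Polynomials are normalized to have a coefficient equal to $1$. By the Gauss lemma, a factor of a polynomial has no larger height than the polynomial.

Set $k:=\lfloor\epsilon n\rfloor$ with $\epsilon>0$ small. Let $m\in\{k,2k\}$, $q:=d^m$ and $M:=\lceil q^{1-\gamma/3}\rceil$. The set $f^{-m}(\beta)$ consists of $q$ distinct finite points $y$ of bounded height, and $h(\widehat y)=O(m)$. Let $I_m$ be the space of polynomials in $\Kb[z,v]$ of degree at most $M$ which vanish at all the $\widehat y$. It has codimension at most $q$. By Cramer's rule, it has a basis of height at most $q^C$.

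\medskip\noindent
{\bf Claim.} For one of the two values of $m$, an element $P$ of this basis does not vanish at $\widehat a_{n-m}$.

\medskip
Assume the contrary. We have $h(a_{n-m})\geq d^{n/2}$. So, by taking resultants, $\widehat a_{n-m}$ is not a common zero of two coprime polynomials of degree and height at most $d^{Ck}$, provided that $\epsilon$ is small. Therefore, the greatest common divisor of $I_m$ has an irreducible factor vanishing at $\widehat a_{n-m}$. This factor defines a curve $Z^{(m)}$ of height at most $q^C$, which is horizontal because $h(a_{n-m})$ is large. Its degree $e$ satisfies $\binom{M+2}2-\binom{M-e+2}2\le q$. Hence $e\le2q/M\le d^{\gamma k}$.

Now $\widehat a_{n-2k}$ lies on $Z^{(2k)}$ and on the pull-back of $Z^{(k)}$ by $\widehat f^k$. The same resultant argument shows that $\widehat f^k(Z^{(2k)})\subset Z^{(k)}$. This contradicts Lemma \ref{l:riccati} and proves the claim.

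\medskip
Set $z:=a_{n-m}$ and $\ell_w:=\max_y\log^+(1/|z-y|_w)$. The derivation $\partial$ lowers the order of a Puiseux series by at most $1+\sigma_w$, where $\sigma_w$ is the order of vanishing of $ds$. Since $P(\widehat y)=0$ for all $y$, we get
$$\log|P(\widehat z)|_w\le\log\|P\|_w+M\log^+\|\widehat z\|_w-(\ell_w-1-\sigma_w)^+.$$
We have $h(\widehat z)=O(d^{n-m})$. So the product formula gives $\int(\ell_w-1)^+dw\le CMd^{n-m}+q^C$.

Finally, \eqref{e:green} and the ultrametric inequality give
$$\lambda_w(a_n,\beta)\le\sum_y\lambda_w(z,y)+4q\|u_w\|_\infty\le\ell_w+2\sum_y\log^+|y|_w+\sum_{y\ne y'}\lambda_w(y,y')+4q\|u_w\|_\infty.$$
The last three terms have integral $O(q^2)$. Thus $T_n(a)\le Cd^nq^{-\gamma/3}+q^C$, and the proposition follows.
\endproof

\section{Galois theoretic arguments}\label{s:galois}

We now show that transverse intersections prevent splitting. Consider the fields $L_j:=\Kb(x_j)$, where $x_0$ is an indeterminate and $f(x_{j+1})=x_j$. Let $M_j$ be the largest extension of $L_0$ in $L_j$ which is unramified above all wandering points.

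\begin{lemma}\label{l:tower}
There is $r\geq1$ such that $M_r=M_{r-1}$.
\end{lemma}

\proof
Let $\sigma:L_j\to L_{j+1}$ be the shift $x_i\mapsto x_{i+1}$. The extension $M_jL_1/L_1$ is unramified above wandering points. Hence $M_j\subset\sigma(M_j)$. This extension has degree $d$, and both fields have genus zero by L\"uroth's theorem.

Let $c$ be a wandering critical point. There are $[M_j:L_0]$ places of $\sigma(M_j)$ above $x_1=c$, and they are ramified over $L_0$. As $M_j/L_0$ is unramified above $f(c)$, they are ramified over $M_j$. The Riemann--Hurwitz formula gives $[M_j:L_0]\le2d-2$. So the increasing sequence $(M_j)$ is stationary.
\endproof

Let $\pi=f^r\circ\pi':W\to\P^1$ be the Galois closure of $f^r$, with group $G$. Let $\mathcal Q$ be the set of points of $W$ above the points $c_j$, where $c$ is a wandering critical point and $0\le j\le r$. It contains all the ramification points with wandering image. Denote by $I_Q\subset G$ the stabilizer of $Q\in\mathcal Q$.

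A finite extension of $K$ can only increase the number of factors. So we assume that all these objects are defined over $K$. After shrinking $U$, the map $\pi$ extends to a family of connected smooth $G$-covers $W_t\to\P^1$, $t\in U$, with constant ramification data, in which $Q(t)$ has stabilizer $I_Q$.

Fix a sequence $y_n\in\P^1(\Kb)$ with $y_0=\beta$ and $f(y_{n+1})=y_n$. Set $D_n:=[K(y_n):K]$. Choose $\xi_n\in W(\Kb)$ with $\pi'(\xi_n)=y_{n+r}$, so that $\pi(\xi_n)=y_n$. Let $Y_n$ and $\widetilde Y_n$ be the normalizations of $U$ in $K(y_n)$ and $K(\xi_n)$. As $y_n$ is not a branch point, $\widetilde Y_n\to Y_n$ is Galois with a group $H_n\subset G$. The \emph{slope} of $Y_n$ at a point is the slope of the corresponding branch of its image by $(t,y_n)$ in $U\times\P^1$. The point is \emph{vertical} if this slope is infinite.

\begin{lemma}\label{l:nosplit}
If $H_n$ contains $I_Q$ for every $Q\in\mathcal Q$, then $D_{n+r}=dD_{n+r-1}$.
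\end{lemma}

\proof
The groups $I_Q$ generate a normal subgroup $G^+$ of $G$. For $j\le r$, let $G_j$ be the subgroup fixing $L_j$. Then $M_j$ is the fixed field of $G^+G_j$. By Lemma \ref{l:tower}, $G^+G_r=G^+G_{r-1}$, and hence $G_{r-1}=(G^+\cap G_{r-1})G_r$. So $H_n\cap G_r$ has index $d$ in $H_n\cap G_{r-1}$. These two groups have fixed fields $K(y_{n+r})$ and $K(y_{n+r-1})$.
\endproof

\begin{definition}\rm
Let $Q\in\mathcal Q$ and $a:=\pi(Q)$. A \emph{collision with $Q$ at level $n$} is a point $P\in\widetilde Y_n$, above some $t\in U$, such that $\xi_n(P)=Q(t)$. Let $P_m$ be its image in $Y_m$ for $m\le n$, so that $y_m(P_m)=a_{n-m}(t)$. The collision is \emph{simple} if, for some $m<n$, the map $Y_m\to U$ is unramified at $P_m$ and the slope of $Y_m$ at $P_m$ differs from the slope of $a_{n-m}$ at $t$.
\end{definition}

\begin{lemma}\label{l:inertia}
If there is a simple collision with $Q$ at level $n$, then $I_Q\subset H_n$.
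\end{lemma}

\proof
Near $P_m$, we view $y_m$ as a function of the parameter $s$. The restriction of $f_s^{n-m}(z)-y_m(s)$ to the graph of $a$ has a simple zero at $t$. So the curve $\{f_s^{n-m}(z)=y_m(s)\}$ is smooth at $(t,a(t))$ and transverse to this graph. It is the branch of $Y_n$ at $P_n$. Hence $y_n-a$ has a simple zero at $P_n$.

Near $Q(t)$, the cover is given by $\zeta^e=z-a(s)$ with $e=\#I_Q$. So the stabilizer of $P$ in $H_n$ has order at least $e$. It fixes $Q(t)$, and is therefore equal to $I_Q$.
\endproof

\section{Proof of the main result}

We keep the above notation. A \emph{test point} for a wandering $a\in\P^1(K)$ is a point $R$ of some $Y_m$, above a parameter $t_1\in U(\Qb)$, such that $a(t_1)$ is wandering and $y_m(R)$ is not periodic for $f_{t_1}$. It is then a test point for every $a_j$. Every point of $Y_0=U$ of large height is a test point. The next lemma is the place where vertical tangencies produce transversality.

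\begin{lemma}\label{l:modp}
Let $Q\in\mathcal Q$, let $R\in Y_m$ be a test point for $a:=\pi(Q)$, and let $S$ be a large enough finite set of primes. For all $n$ outside a set of density zero, there is a collision $P$ with $Q$ at level $n$ such that $P_m\ne R$ and $P_m$ is congruent to $R$ modulo a prime not above $S$. If $R$ is vertical, this collision is simple.
\end{lemma}

\proof
We spread out all the data over a ring of $S$-integers. We get smooth models $\mathcal U$, $\mathcal Y_m$ and $\mathcal W$, where $\mathcal U$ has geometrically irreducible fibres, $\mathcal Y_m\to\mathcal U$ is finite and $\mathcal W\to\mathcal U$ is proper. The point $R$ is integral, and $f,\pi,Q,\beta,y_m$ extend to morphisms. In particular, every $a_j$ is a morphism $\mathcal U\to\P^1$.

The resultant identity gives a constant $C$ such that $\deg f(u)\geq d\deg u-C$ for all rational functions $u$ on $B$ and on almost all of its reductions. Fix $j$ with $\deg a_j>C+\deg\beta$. This inequality persists modulo almost all primes. So, for $S$ large and $n\geq j$, the functions $a_n$ and $\beta$ are distinct modulo every prime outside $S$.

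Take a point of $\widetilde Y_n$ above $R$ and let $\xi\in W_{t_1}$ be the value of $\xi_n$ there. Then $\pi(\xi)\in f_{t_1}^{-(n-m)}(y_m(R))$. By Proposition \ref{p:density}, for $n$ outside a set of density zero, $\xi$ is congruent to $Q(t_1)$ modulo a prime $\mathfrak p$ not above $S$.

Over a suitable number field, let $\mathcal Z$ be the closure of the image of $\widetilde Y_n$ in $\mathcal Y_m\times_{\mathcal U}\mathcal W$. This is an integral scheme of dimension $2$. It meets the Cartier divisor defined by $Q$ at the reduction of $(R,\xi)$ modulo $\mathfrak p$. By Krull's theorem, the intersection contains a curve through this point. The curve is not in the fibre above $\mathfrak p$, since otherwise $a_n$ would equal $\beta$ modulo $\mathfrak p$. So its generic point gives a collision $P$ with $P_m$ congruent to $R$. As $a(t_1)$ is wandering, we have $P_m=R$ for at most one $n$.

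Assume now that $R$ is vertical. Choose a local coordinate $s$ at $t_1$, and a coordinate on $\P^1$ for which $y_m(R)$ is finite. We can take $S$ so large that these remain coordinates modulo the primes outside $S$. We can also assume that no ramification point of $Y_m\to U$ other than $R$, and no pole of $ds/dy_m$, is congruent to $R$, and that $ds/dy_m$ is regular on $\mathcal Y_m$ along $R$. This function vanishes at $R$. So $Y_m\to U$ is unramified at $P_m$, and the slope of $Y_m$ at $P_m$ is not integral at the prime under consideration. The slope of $a_{n-m}$ is integral there, because $a_{n-m}$ is a morphism on $\mathcal U$. Hence the collision is simple.
\endproof

Since $S$ can be enlarged at will, the collisions given by this lemma lie above infinitely many parameters.

\begin{lemma}\label{l:dichotomy}
Either $f$ is special, or every wandering critical point has a vertical test point.
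\end{lemma}

\proof
Let $c$ be a wandering critical point with no vertical test point. Let $\mathcal R$ be the set of $t\in U$ above which some $Y_m$ has a vertical point.

\medskip\noindent
{\bf Claim 1.} The set $\mathcal R$ is infinite.

\medskip
Assume the contrary. Let $E$ be a number field over which $U,f,\beta,c$ and the points of $\mathcal R$ are defined. Choose discs $\Omega'\Subset\Omega\Subset U(\C)\setminus\mathcal R$ with $m_c(\Omega')>0$. As $m_c$ has no atoms, we can assume that over $\Omega$ there are three disjoint holomorphic graphs of periodic points whose orbits avoid $\beta$. Send them to $0,1,\infty$ by a holomorphic change of coordinate.

Over $\Omega$, each conjugate over $E$ of a curve $Y_m$ is a multivalued function which omits $0,1,\infty$ and has finite slopes. Pull back the hyperbolic metric of $\C\setminus\{0,1\}$ by its branches and take the maximum. We get a continuous pseudo-metric $\rho|dt|$ with $\Delta\log\rho\geq\rho^2$ in the sense of distributions. The branch points are removable here because $\rho$ is locally bounded. By the Ahlfors--Schwarz lemma, $\rho|dt|$ is at most the Poincar\'e metric of $\Omega$. So all these curves have uniformly bounded spherical slopes over $\Omega'$.

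By Lemma \ref{l:modp}, there are infinitely many $t\notin\mathcal R$ above which some $Y_n$ meets the graph of $c$, and necessarily $n\to\infty$. By (L2), the slope of $c_k$ at such a $t$ is a slope of $Y_{n-k}$ for $1\le k\le n$. So $\|\partial_tc_k\|\le C$ at all the conjugates of $t$ in $\Omega'$. By \eqref{e:small} and equidistribution, the same bound holds on the support of $m_c$ in $\Omega'$ for every $k\geq 1$. This contradicts Lemma \ref{l:growth}.

\medskip\noindent
{\bf Claim 2.} Above all but finitely many $t\in\mathcal R$, there is a vertical point $R$ of some $Y_m$ such that $y_m(R)$ is not periodic.

\medskip
Let $t\in\mathcal R$ be an exception and let $R\in Y_m$ be vertical above $t$. Then $b:=y_m(R)$ has some period $p$. Since $Y_0$ has no vertical point, (L1) shows that the cycle of $b$ contains a critical point. So the local degree $e$ of $f_t^p$ at $b$ satisfies $2\le e\le2^{2d-2}$. By (L1) again, all the points of $Y_{m+kp}$ above $R$ are vertical. Their values are therefore periodic, hence equal to $b$. It follows that $D_{m+kp}\le e^kD_m$.

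Take a local parameter $s$ at $t$ and a coordinate $z$ centred at the continuation of $b$. Then $f_s^p(z)=O(z^e)+O(sz)$. Along a compatible sequence of points above $R$, set $\ell_k:=\ord(y_{m+kp})/\ord(s)$. We have $\ell_0<\infty$ because $\beta$ is not periodic, and $\ell_k\geq\min(e\ell_{k+1},1+\ell_{k+1})$. Hence $\ell_k=O(e^{-k})$. On the other hand, $\ell_k\geq1/D_{m+kp}$.

We conclude that $D_n^{1/n}\to e^{1/p}$. The limit does not depend on $t$, so $p$ is bounded. Since $\beta(t)$ has period $p$, there are only finitely many exceptions.

\medskip
By Claim 2 and the choice of $c$, we have $\hh_t(c)=0$ for all but finitely many $t\in\mathcal R$. Let $c'$ be another wandering critical point. If it has no vertical test point, the same property holds for $c'$. Otherwise, Lemma \ref{l:modp} gives simple collisions with a point $Q$ above $c'$, over infinitely many parameters. By (L2), the corresponding points of $Y_n$ are vertical. So these parameters are in $\mathcal R$, and $\hh_t(c')\to0$ along them by \eqref{e:small}. In both cases, using Claim 1 in the first one, Lemma \ref{l:prop} applies to $c$ and $c'$. Thus $f$ is special.
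\endproof

\begin{proposition}\label{p:H}
Under hypothesis {\rm(H)}, the pair $(f,\beta)$ is eventually stable.
\end{proposition}

\proof
If it is not, we can choose the $y_n$ successively so that $(f,y_n)$ is not eventually stable over $K(y_n)$. Then $D_{n+1}<dD_n$ for infinitely many $n$. By Lemma \ref{l:nosplit}, it is enough to show that for each $Q\in\mathcal Q$ we have $I_Q\subset H_n$ for all large $n$.

We first note that there are simple collisions with $Q$ at all levels outside a set of density zero. If $f$ is not special, this follows from Lemmas \ref{l:dichotomy} and \ref{l:modp}. If $f$ is special, apply Lemma \ref{l:modp} to a test point $t_1\in Y_0$. Take $S$ so large that no point other than $t_1$ in the finite set of Proposition \ref{p:special} is congruent to $t_1$. The collisions are then simple with $m=0$. By Lemmas \ref{l:inertia} and \ref{l:nosplit}, we have $D_{n+1}=dD_n$ outside a set of density zero. Hence
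\begin{equation}\label{e:Dn}
D_n=d^{n-o(n)}.
\end{equation}

Suppose now that $I_Q\not\subset H_n$ for infinitely many $n$, and consider only these $n$. Set $a:=\pi(Q)$. We apply Section \ref{s:green} over $E=K$, with $\phi=f$ and $S=B\setminus U$. Let $Z\subset f^{-n}(\beta)$ be the set of the $D_n$ conjugates of $y_n$.

By Lemma \ref{l:inertia}, no collision with $Q$ at level $n$ is simple. So all of them lie above parameters $t$ with $\lambda_t(a_n,\beta)\geq2$. For $w$ above $t\in U$, we have $\lambda_{Q,w}(\xi_n)\le\lambda_w(y_n,a)$, and \eqref{e:green} gives $\sum_{y\in Z}\lambda_w(y,a)\le\lambda_t(a_n,\beta)$. Therefore,
$$D_n\int_{S^c}\lambda_{Q,w}(\xi_n)\,dw\le2T_n(a).$$
For the places in $S$, we use Lemma \ref{l:kernel}(2) with $N=d^n$, first for $Z$ and then for $f^{-n}(\beta)$. Together with \eqref{e:green}, this gives
\begin{align*}
D_n\int_Sg_w(y_n,a)\,dw&\le\int_S\sum_{y\in f^{-n}(\beta)}\Delta_w(y,a)\,dw+Cnd^{n/2}\\
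&\le\int_Sg_w(a_n,\beta)\,dw+Cnd^{n/2}\le T_n(a)+Cnd^{n/2}.
\end{align*}
By Proposition \ref{p:contact} and \eqref{e:Dn}, both bounds are $o(D_n)$. This contradicts Lemma \ref{l:escape} for the points $\xi_n$, because $\hh(a)>0$.
\endproof

\proof[{\bf End of the proof of Theorem \ref{t:main}}]
We are free to replace $K$ by a finite extension.

\medskip\noindent
{\bf Case 1.} Assume that $f$ is isotrivial. We can suppose that $f\in k(z)$, and then $\beta$ is transcendental over $k$. The equation $f^n(z)=\beta$ is irreducible over $k(\beta)$. Let $K_0$ be the algebraic closure of $k(\beta)$ in $K$. It is finite over $k(\beta)$, and the equation has at most $[K_0:k(\beta)]$ factors over $K$.

\medskip\noindent
{\bf Case 2.} Assume that $f$ is not isotrivial and $K=\Qb(B)$. By Thurston's rigidity theorem \cite{DH}, a non-isotrivial map whose critical points are all preperiodic is a flexible Latt\`es map. So $f$ has a wandering critical point. The sets $f^{-n}(\beta)$ are pairwise disjoint, so there is $m$ such that they contain no critical point for $n\geq m$. After a finite extension, each point of $f^{-m}(\beta)$ satisfies (H). The result follows from Proposition \ref{p:H}.

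\medskip\noindent
{\bf Case 3.} Assume that $f$ is not isotrivial and $K$ is arbitrary. We can find a smooth morphism $V\to T$ of smooth irreducible varieties over $\Qb$, with geometrically irreducible fibres, and an embedding $\Qb(T)\subset k$, such that $K$ is the function field of $V_k$. We choose them so that $f$ and $\beta$ extend over $V$. After shrinking $V$, no member of the family is a flexible Latt\`es map, and the family is not isotrivial on any fibre.

There is $x\in V(\Qb)$ such that $\beta(x)$ is not periodic. Indeed, take any algebraic point of $V$ and a $p$-adic field over which it is defined and its map has good reduction. The nearby points over this field also give maps with good reduction. So the periods of their rational cycles are uniformly bounded \cite[Th.~2.21 and 2.28]{Si}. The algebraic points of this neighbourhood are Zariski dense, while periodicity of $\beta$ with bounded period is a proper closed condition. This gives $x$.

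Let $B$ be an irreducible curve through $x$ in a fibre of $V\to T$ along which $f$ is not isotrivial. Case 2 applies over its function field. For each $n$, the factorization of $f^n(z)=\beta$ over $K$ is defined over the function field of $V':=V\times_TT'$, for some finite cover $T'\to T$ with $T'$ normal. The variety $V'$ is normal and contains a copy of $B$. After a change of coordinate, the equation is monic over the local ring of $V'$ along $B$. By normality, its monic factors have coefficients in this ring and specialize to $B$. So there are no more factors over $K$ than over $\Qb(B)$, and their number is bounded.

\medskip
Finally, the number of factors is non-decreasing in $n$. Once it is constant, the degree of each factor is multiplied by $d$ at every step. This gives the lower bound for $[K(y):K]$, which conversely implies that there are at most $1/\kappa$ factors.
\endproof

\begin{thebibliography}{99}

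\bibitem{Ba1} M. Baker, A lower bound for average values of dynamical Green's functions, \emph{Math. Res. Lett.} {\bf 13} (2006).

\bibitem{Ba2} M. Baker, A finiteness theorem for canonical heights attached to rational maps over function fields, \emph{J. Reine Angew. Math.} {\bf 626} (2009).

\bibitem{BDM} M. Baker and L. DeMarco, Preperiodic points and unlikely intersections, \emph{Duke Math. J.} {\bf 159} (2011).

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Amer. Math. Soc., 2010.

\bibitem{BD} F. Berteloot and T.-C. Dinh, The Mandelbrot set is the shadow of a Julia set, arXiv preprint, 2019.

\bibitem{BDGHT} A. Bridy, J. R. Doyle, D. Ghioca, L.-C. Hsia and T. J. Tucker, Finite index theorems for iterated Galois groups of unicritical polynomials, arXiv:1810.00990.

\bibitem{BT} A. Bridy and T. J. Tucker, Finite index theorems for iterated Galois groups of cubic polynomials, \emph{Math. Ann.} {\bf 373} (2019).

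\bibitem{CS} G. Call and J. H. Silverman, Canonical heights on varieties with morphisms, \emph{Compositio Math.} {\bf 89} (1993).

\bibitem{CLT} A. Chambert-Loir and A. Thuillier, Mesures de Mahler et \'equidistribution logarithmique, \emph{Ann. Inst. Fourier} {\bf 59} (2009).

\bibitem{DGV} H. De Th\'elin, T. Gauthier and G. Vigny, Parametric Lyapunov exponents, arXiv:2003.14355.

\bibitem{DH} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} {\bf 171} (1993).

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} {\bf 335} (2006).

\bibitem{Gu} W. Gubler, Equidistribution over function fields, \emph{Manuscripta Math.} {\bf 127} (2008).

\bibitem{In} P. Ingram, Arboreal Galois representations and uniformization of polynomial dynamics, \emph{Bull. Lond. Math. Soc.} {\bf 45} (2013).

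\bibitem{JX} Z. Ji and J. Xie, Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation, arXiv:2607.12561.

\bibitem{JL} R. Jones and A. Levy, Eventually stable rational functions, arXiv:1603.00673.

\bibitem{Ko} E. R. Kolchin, Rational approximation to solutions of algebraic differential equations, \emph{Proc. Amer. Math. Soc.} {\bf 10} (1959).

\bibitem{Le} G. Levin, Perturbations of weakly expanding critical orbits, in \emph{Frontiers in complex dynamics}, Princeton Univ. Press, 2014.

\bibitem{Os} C. F. Osgood, An effective lower bound on the ``diophantine approximation'' of algebraic functions by rational functions, \emph{Mathematika} {\bf 20} (1973).

\bibitem{Si} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Springer, 2007.

\bibitem{So} V. A. Sookdeo, Integer points in backward orbits, \emph{J. Number Theory} {\bf 131} (2011).

\bibitem{Yu} X. Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} {\bf 173} (2008).

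\bibitem{YZ} X. Yuan and S.-W. Zhang, Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.

\bibitem{Zh} S.-W. Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} {\bf 4} (1995).

\end{thebibliography}

\end{document}
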